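\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{thmBbis}{Theorem B$'$}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\nc{\Bun}{\on{Bun}}\nc{\Shv}{\on{Shv}}\nc{\HL}{\on{Shv}_{\mathrm{HL}}}
\nc{\Rep}{\on{Rep}}\nc{\Vect}{\on{Vect}}\nc{\Hom}{\on{Hom}}
\nc{\Tr}{\on{Tr}}\nc{\Frob}{\on{Frob}}\nc{\Funct}{\on{Funct}}
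\nc{\Sht}{\on{Sht}}\nc{\Loc}{\on{Loc}}\nc{\Nilp}{\on{Nilp}}
\nc{\SSupp}{\on{SS}}\nc{\Hk}{\on{Hk}}\nc{\Gr}{\on{Gr}}
\nc{\ev}{\on{ev}}\nc{\id}{\on{id}}\nc{\pr}{\on{pr}}\nc{\pt}{\on{pt}}
\nc{\ad}{\on{ad}}\nc{\Sym}{\on{Sym}}
\DeclareMathOperator*{\colim}{colim}
\nc{\Fq}{\mathbb F_q}\nc{\e}{\mathsf e}\nc{\Gch}{\check G}
\nc{\F}{\mathcal F}\nc{\G}{\mathcal G}\nc{\E}{\mathcal E}
\nc{\A}{\mathcal A}\nc{\B}{\mathcal B}\nc{\C}{\mathcal C}
\nc{\V}{\mathcal V}\nc{\cS}{\mathcal S}\nc{\cO}{\mathcal O}
\nc{\bR}{\mathbf R}\nc{\bL}{\mathbf L}\nc{\bH}{\mathbf H}
\nc{\sH}{\mathsf H}\nc{\sQ}{\mathsf Q}\nc{\sq}{\mathsf q}\nc{\sR}{\mathsf R}
\nc{\g}{\mathfrak g}\nc{\m}{\mathfrak m}\nc{\one}{\mathbf 1}

\begin{document}

\title{Miraculous duality with ramification and the trace of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hecke-lisse $\ell$-adic sheaves on the stack of $G$-bundles with level structure on a curve over $\Fq$, allowing wild ramification. For a class of levels that we call spherical, and in characteristic prime to the order of the Weyl group, we prove that this DG category is self-dual, with unit a projection of the miraculous kernel $\Delta_!(\overline{\mathbb Q}_\ell)$. We deduce that its trace of Frobenius is the space of compactly supported automorphic functions, and that inserting Hecke functors yields the cohomology of shtukas. This extends the trace theorem of Arinkin, Gaitsgory, Kazhdan, Raskin, Rozenblyum and Varshavsky to the ramified setting. The result reaches every cuspidal automorphic representation of $GL_n$, of any conductor. Combined with Deligne--Lusztig varieties, it reaches all automorphic functions of squarefree level on any split reductive group.
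\end{abstract}

\maketitle

\section{Introduction and main results}

Three themes run through this paper:
\begin{itemize}
\item miraculous duality on the stack of $G$-bundles with level structure;
\item a K\"unneth formula for Hecke-lisse sheaves;
\item ramified automorphic functions as a categorical trace of Frobenius.
\end{itemize}
After recalling the unramified picture, we state our main results, Theorems \ref{A} and \ref{B}, and the two results on which they rest, Theorems \ref{C} and \ref{D}.

\ssec{Miraculous duality and its arithmetic use}

\sssec{}
Let $X$ be a smooth projective curve and $G$ a reductive group. As $\Bun_G$ is not quasi-compact, Verdier duality does not identify its category of sheaves with the dual category. Drinfeld proposed to use instead the $!$-pushforward of the constant sheaf along the diagonal, and Gaitsgory \cite{Gai1} proved that this kernel does give a self-duality, called \emph{miraculous}. The discrepancy between the two dualities is the Deligne--Lusztig functor. It was computed by Chen \cite{Che} on the automorphic side and by Beraldo \cite{Ber} on the spectral side, where it is governed by the semisimple local systems.

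\sssec{}
This duality is also what connects geometric Langlands to automorphic forms. By \cite{AGKRRV2}, on sheaves with nilpotent singular support it is given by the pairing
\begin{equation}\label{eq:ev}
\ev(\F,\G):=C_c(\F\otimes\G),
\end{equation}
the compactly supported cohomology of the ordinary tensor product. Using this, \cite{AGKRRV3} shows that, over a finite field, the trace of Frobenius on this category is the space of compactly supported unramified automorphic functions.

\sssec{}
Most automorphic forms are ramified, and the extension of this picture to them is part of the program of \cite{Gai2}. The unramified arguments do not simply carry over. They use the completeness of the curve along which the Hecke functors move. They also use the geometry of $\Bun_G$ at infinity, and Drinfeld and Gaitsgory point out in \cite[\S0.4]{DG} that their analysis of it fails for levels deeper than parabolic ones. (For Iwahori level, see \cite{Nam}.) We will construct the duality with ramification, without any analysis at infinity.

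\ssec{Level structures and Hecke-lisse sheaves}

\sssec{}
From now on $X$ is smooth, projective and geometrically connected over $\Fq$, of characteristic $p$, and $G$ is split and connected. Fix a nonempty finite subscheme $N\subset X$, not necessarily reduced, and put $U:=X-N$. All geometric objects are base changed to $k:=\overline{\mathbb F}_q$, and $\Frob$ is the geometric Frobenius. Coefficients are in $\e:=\overline{\mathbb Q}_\ell$, with $\ell\ne p$.

For a subgroup $P\subseteq G$, let $P_N$ be the algebraic group of maps $N\to P$. A \emph{level} is a smooth connected closed subgroup $K\subseteq G_N$, defined over $\Fq$, which is a product over the points of $N$. We set $\Bun_K:=\Bun_{G,N}/K$, where $\Bun_{G,N}$ classifies $G$-bundles trivialized along $N$.

\begin{defn}
A level $K$ is \emph{spherical} if, for each parabolic $P\subseteq G$, the group $P_N$ acts on $G_N/K$ with finitely many orbits and smooth stabilizers.
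\end{defn}

\begin{example}\label{ex:tame}
Let $N$ be reduced. Parabolic subgroups of $G_N$ are spherical, and so is the unipotent radical of a Borel subgroup. This follows from the Bruhat decomposition.
\end{example}

\begin{example}\label{ex:new}
Let $G=GL_n$, let $N$ be arbitrary, and let $K_1(N)$ be the stabilizer of a basis vector of $\cO_N^n$. This level is spherical. Indeed, diagonal matrices already have finitely many orbits on $\cO_N^n$, and the stabilizer of a vector in $P_N$ is open in an affine subspace of the space of matrices.
\end{example}

\sssec{}
Let $\bH\subset\Shv(U)$ be the subcategory generated under colimits by lisse sheaves. For an auxiliary stack $Z$, a finite set $I$ and $V\in\Rep(\Gch)^{\otimes I}$, we have the Hecke functor
$$\sH_V:\Shv(\Bun_K\times Z)\longrightarrow\Shv(\Bun_K\times Z\times U^I).$$
Following \cite{AGKRRV1}, we call $\F\in\Shv(\Bun_K\times Z)$ \emph{Hecke-lisse} if
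$$\sH_V(\F)\in\Shv(\Bun_K\times Z)\otimes\bH\qquad\text{for all }V\in\Rep(\Gch).$$
These objects form a full subcategory $\HL(\Bun_K\times Z)$, closed under colimits and containing all Hecke eigensheaves. In the unramified case, and with $Z=\pt$, it is the category of sheaves with nilpotent singular support.

\ssec{Duality and the trace of Frobenius}

\begin{mainthm}[Miraculous duality]\label{A}
Assume that $K$ is spherical and that $p$ does not divide the order of the Weyl group. Then \eqref{eq:ev} is the counit of a self-duality of $\HL(\Bun_K)$. The unit is the object $\sq=\sQ(\Delta_!\e)$ of Theorem \ref{C} below.
\end{mainthm}

\sssec{}
A continuous endofunctor of a dualizable DG category has a trace, which is a complex of vector spaces. The functor $\sH_V$ maps $\HL(\Bun_K)$ to $\HL(\Bun_K)\otimes\bH^{\otimes I}$, so its composition with $\Frob^*$ has a trace in $\bH^{\otimes I}$. Let $\Sht_I(V)\in\Shv(U^I)$ be the compactly supported cohomology, relative to $U^I$, of the stack of shtukas of level $K$, with coefficients in the Satake sheaf of $V$.

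\begin{mainthm}[Trace formula]\label{B}
Under the hypotheses of Theorem \ref{A}, there is a canonical isomorphism
$$\Tr\big(\Frob^*,\HL(\Bun_K)\big)\simeq\Funct_c(\Bun_K(\Fq)).$$
More generally, there are isomorphisms
$$\Tr\big(\Frob^*\circ\sH_V,\HL(\Bun_K)\big)\simeq\Sht_I(V),$$
natural in $V$ and compatible with fusion and with the partial Frobenius morphisms.
\end{mainthm}

In particular, the first trace lies in degree zero. The compatibilities imply that the isomorphism respects the excursion operators of \cite{Laf}, among which are the Hecke operators at the places of $U$.

\sssec{}
By \cite{JPSS}, every cuspidal automorphic representation of $GL_n$ has a nonzero vector of level $K_1(N)$ for some $N$. So, for $p>n$, Theorem \ref{B} and Example \ref{ex:new} realize all of them in categorical traces, however wild their ramification.

\sssec{}
For general $G$, we can reach all automorphic functions of squarefree level. Let $N$ be reduced, and let $K$ be the unipotent radical of a rational Borel subgroup of $G_N$. Let $w\in G_N(k)$ normalize a rational maximal torus of that Borel subgroup. The pairs of level structures in relative position $KwK$ define an endofunctor $T_w$ of $\HL(\Bun_K)$. Consider the Deligne--Lusztig variety
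$$Y_w:=\{gK\in G_N/K\;:\;g^{-1}\Frob(g)\in KwK\}.$$

\begin{thmBbis}
If $p$ does not divide the order of the Weyl group, then
$$\Tr\big(\Frob^*\circ T_w,\HL(\Bun_K)\big)\simeq\Big(\Funct_c(\Bun_{G,N}(\Fq))\otimes C_c(Y_w)\Big)_{G_N(\Fq)}.$$
\end{thmBbis}

Every irreducible representation of $G_N(\Fq)$ occurs in the cohomology of some $Y_w$, by \cite[Corollary 7.7]{DL}. Hence these traces see all of $\Funct_c(\Bun_{G,N}(\Fq))$, including the forms with depth zero supercuspidal components.

\ssec{The two ingredients}

The first ingredient holds at every level and in every characteristic.

\begin{mainthm}[Projection]\label{C}
Let $K$ be any level. There is a continuous endofunctor $\sQ$ of $\Shv(\Bun_K\times Z)$, commuting with Hecke functors and with $*$-pullback, $!$-pushforward and tensor product in the variable $Z$, such that:
\begin{enumerate}
\item $\sQ$ takes values in $\HL(\Bun_K\times Z)$;
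\item the restriction of $\sQ$ to $\HL(\Bun_K\times Z)$ is canonically the identity;
\item for $\sq:=\sQ(\Delta_!\e)\in\Shv(\Bun_K\times\Bun_K)$, there is a canonical isomorphism
$$C_c\big(\Bun_K,(\Frob,\id)^*\sq\big)\simeq\Funct_c(\Bun_K(\Fq)).$$
\end{enumerate}
\end{mainthm}

The second says that, at a spherical level, Hecke-lisse sheaves do not vary in continuous families.

\begin{mainthm}[K\"unneth formula]\label{D}
Under the hypotheses of Theorem \ref{A}, external tensor product is an equivalence
$$\HL(\Bun_K)\otimes\Shv(Z)\xrightarrow{\;\simeq\;}\HL(\Bun_K\times Z)$$
for every smooth stack $Z$.
\end{mainthm}

\begin{rem}
The overall plan (a projector, a bound on singular supports, a K\"unneth formula, and Xue's smoothness theorem \cite{Xue}) is that of \cite{AGKRRV1,AGKRRV2,AGKRRV3}. Three points are different here.
\begin{itemize}
\item Over a complete curve, Beilinson's projector is an adjoint of the inclusion, and integration along the curve is proper. Over $U$ we integrate with compact supports. We obtain only a retraction, with no natural transformation to or from the identity, and we show that this is enough.
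\item We deduce the K\"unneth formula from a commutation property of colocalizations, rather than from compact generators.
\item The nilpotent cone is not half-dimensional at a general level. Sphericity is the condition under which we prove that it is.
\end{itemize}
For the relation between categorical traces and Deligne--Lusztig theory over a finite field, see \cite{GRV}.
\end{rem}

\begin{rem}
Two things are not done. First, principal levels of non-abelian groups are not spherical, and for them we only have Theorem \ref{C}. We do not expect Theorem \ref{D} there, as $G_N$ moves Hecke-lisse sheaves in families. Second, we do not compare the isomorphism of Theorem \ref{B} with the local term map of \cite{AGKRRV3}.
\end{rem}

\ssec{Structure of the paper}

Theorem \ref{C} is proved in Section \ref{sec:C}. Section \ref{sec:SS} bounds the singular support of Hecke-lisse sheaves. Theorem \ref{D} is proved in Section \ref{sec:D}, and Theorems \ref{A}, \ref{B} and B$'$ in Section \ref{sec:AB}.

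\ssec{Conventions and notation}

Stacks are algebraic, locally of finite type, with affine diagonal. For a scheme of finite type, $\Shv$ is the ind-completion of the constructible derived category. It is left and right complete, for both the ordinary and the perverse t-structure. It extends to stacks by smooth descent, and is then compactly generated by $!$-pushforwards from charts. The functors $f^*$, $f_!$ and $\otimes$ are continuous, and satisfy base change and the projection formula. The functor $\boxtimes:\Shv(A)\otimes\Shv(B)\to\Shv(A\times B)$ is fully faithful and preserves compactness. For all this, see \cite{AGKRRV1} and the appendices of \cite{AGKRRV1,AGKRRV2}.

Tate twists are ignored. We write $\pi$ for the projection forgetting a factor $U$, and $\pi_\natural:=\pi_![2]$ for the left adjoint of $\pi^*$. Hecke functors are normalized so that the trivial representation acts as $\pi^*$. On $\Bun_K\times\Bun_K$ they act in the first variable, unless we say otherwise.

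\section{Proof of Theorem \ref{C}}\label{sec:C}

In this section, $K$ and $p$ are arbitrary.

\ssec{Two categories of Hecke operators}

\sssec{}
Consider the twisted arrow category of finite sets. Its objects are the maps $I\to J$, and a morphism from $I\to J$ to $I'\to J'$ is a factorization $I\to I'\to J'\to J$. For $T=\pt$ or $T=U$, set
$$\bR(T):=\colim_{I\to J}\;\Rep(\Gch)^{\otimes I}\otimes\Shv(U^J\times T),\qquad\bR:=\bR(\pt).$$
The transition functors are the tensor product of representations and $!$-pushforward along $U^J\to U^{J'}$. Disjoint union of sets, together with tensor product relative to $T$, makes $\bR(T)$ symmetric monoidal.

The functor $\pi^*:\bR\to\bR(U)$ is symmetric monoidal, and it has the termwise left adjoint $\pi_\natural$. There are also symmetric monoidal functors
$$\Shv(U)\to\bR(U),\qquad\tau:\Rep(\Gch)\to\bR(U).$$
The first is the term $I=J=\emptyset$. The second sends $V$ to $V\otimes\Delta_!\e$, in the term where $I$ and $J$ are singletons.

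\sssec{}
The geometric Satake equivalence, with its fusion structure, gives an action of $\bR(T)$ on $\Shv(\Bun_K\times Z\times T)$. For $V\in\Rep(\Gch)^{\otimes J}$ and $\G\in\Shv(U^J\times T)$, it is
$$(V\otimes\G)\star\F=\pr_!\big(\sH_V(\F)\otimes\G\big).$$
It is compatible with $\pi^*$, and it commutes with the operations in $Z$ listed in Theorem \ref{C}. For $V\in\Rep(\Gch)$ we have $\sH_V=\tau(V)\star\pi^*(-)$. So, if $V$ is finite dimensional, $\sH_V$ has the left adjoint $\pi_\natural(\tau(V^*)\star-)$.

\sssec{}\label{sss:L}
The spectral counterpart of $\bR$ is
$$\bL:=\colim_{I\to J}\;\Rep(\Gch)^{\otimes I}\otimes(\bH^{\otimes J})^\vee.$$
As $U$ is an affine curve, $\bH$ is the derived category of ind-lisse sheaves, and it is a gentle Tannakian category in the sense of \cite{AGKRRV1}. We use the following results from \cite[\S\S1, 7, 8]{AGKRRV1}.
\begin{itemize}
\item[(L1)] The tautological functor $\E:\Rep(\Gch)\to\bL\otimes\bH$ is universal. That is, for a symmetric monoidal DG category $\mathbf A$, continuous symmetric monoidal functors $\bL\to\mathbf A$ are the same as such functors $\Rep(\Gch)\to\mathbf A\otimes\bH$.
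\item[(L2)] $\bL$ is the category of quasi-coherent sheaves on the stack of $\Gch$-local systems on $U$ with restricted variation. It is compactly generated. If $m^R$ is the right adjoint of the product $m:\bL\otimes\bL\to\bL$, then $m^R(\one)$ is the unit of a self-duality of $\bL$.
\end{itemize}
Let $\Gamma_!:\bL\to\Vect$ be the functor corresponding to $\one$ under this self-duality. Thus
\begin{equation}\label{eq:Gamma}
(\id\otimes\Gamma_!)\big(m^R(\one)\big)\simeq\one.
\end{equation}

\sssec{}
An object $\G\in\Shv(U^J\times T)$ defines a functor $\pr_!(\G\otimes-):\bH^{\otimes J}\to\Shv(T)$. By the K\"unneth and projection formulas, this yields symmetric monoidal functors
$$\Loc:\bR(T)\longrightarrow\bL\otimes\Shv(T).$$
They are compatible with the adjunction $(\pi_\natural,\pi^*)$, and $\Loc\circ\,\tau\simeq\E$.

\ssec{Lisse families}

\sssec{}
A \emph{family} on a stack $A$ is a collection of continuous functors $\cS_I:\Rep(\Gch)^{\otimes I}\to\Shv(A\times U^I)$, natural in the finite set $I$. Any $r\in\bR$ produces a new family $\cS^r$: for $r=V'\otimes\G$ with $\G\in\Shv(U^J)$,
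$$\cS^r_I(V):=\pr_!\big(\cS_{I\sqcup J}(V\boxtimes V')\otimes\G\big).$$
We say that $\cS$ is \emph{lisse} if each $\cS_I$ lands in $\Shv(A)\otimes\bH^{\otimes I}$.

\begin{lem}\label{lem:family}
An isomorphism $\Loc(r)\simeq\one$ induces an isomorphism $\cS^r\simeq\cS$ for every lisse family $\cS$, functorially in $\cS$.
\end{lem}

\begin{proof}
By the definition of $\bL$ as a colimit, a lisse family is the same as a continuous functor $\overline\cS:\bL\to\Shv(A)$. By the definition of $\Loc$, the family $\cS^r$ corresponds to $\overline\cS(-\otimes\Loc(r))$.
\end{proof}

We will apply this to two kinds of families. The first requires a lemma that will be used again later.

\sssec{}
Let $B$ be a stack, and let $\mathbf B\subseteq\Shv(B)$ be generated by compact objects of $\Shv(B)$. For any stack $A$, the subcategory $\Shv(A)\otimes\mathbf B\subseteq\Shv(A\times B)$ is again generated by compact objects. So there is a continuous colocalization $\Pi\to\id$ onto it.

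\begin{lem}\label{lem:Pi}
The functor $\Pi$ commutes with $-\boxtimes\mathcal L$, for $\mathcal L$ a lisse sheaf on an extra factor $U$. If $A=\Bun_K$, it commutes with $\sH_V$ for $V\in\Rep(\Gch)$.
\end{lem}

\begin{proof}
We may take $V$ finite dimensional. The two functors have the left adjoints $\pi_\natural(-\otimes\mathcal L^\vee)$ and $\pi_\natural(\tau(V^*)\star-)$. All four functors commute with external product by objects of $\Shv(B)$. Hence the two functors preserve both the image of $\Pi$ and its right orthogonal.
\end{proof}

\begin{lem}\label{lem:heckefamily}
If $\F$ is Hecke-lisse, then the family $V\mapsto\sH_V(\F)$ is lisse.
\end{lem}

\begin{proof}
For $i\in I$, let $\Pi_i$ be the colocalization attached to $\bH$ and to the $i$-th factor of $U^I$. Hecke functors at different legs commute, so $\sH_V(\F)$ is fixed by each $\Pi_i$. By Lemma \ref{lem:Pi}, the composition of all the $\Pi_i$ lands in $\Shv(\Bun_K\times Z)\otimes\bH^{\otimes I}$.
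\end{proof}

\sssec{}\label{sss:Xue}
The second family is the cohomology of shtukas. By base change,
$$\Sht_I(V)\simeq\pr_!\,(\Frob,\id)^*\,\sH_V(\Delta_!\e)\in\Shv(U^I).$$
For $I=\emptyset$ this is $\Funct_c(\Bun_K(\Fq))$.

Xue's theorem \cite{Xue} says that, at principal level, each cohomology sheaf of $\Sht_I(V)$ is a filtered colimit of lisse sheaves, and that its geometric monodromy factors through $\pi_1(U)^I$. (She divides by a lattice in the center. This is harmless, because the lattice permutes freely the open and closed substacks indexed by the degree.) The complex is bounded when $V$ is finite dimensional, and irreducible representations of $\pi_1(U)^I$ are external products. So the family is lisse at principal level. By Lang's theorem, the family at level $K$ is obtained by taking coinvariants under the finite group $K(\Fq)$. It is therefore lisse too.

\ssec{The projector}

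\begin{prop}\label{prop:R}
There is an object $\sR\in\bR$, with an isomorphism $\Loc(\sR)\simeq\one$, such that $\tau(V)\otimes\pi^*\sR$ lies in the image of $\bR\otimes\bH\to\bR(U)$ for every $V\in\Rep(\Gch)$.
\end{prop}

\begin{proof}
\step{1}
Let $F_1,F_2$ be two symmetric monoidal functors from $\Rep(\Gch)$ to the same category. The image of $\cO(\Gch)\in\Rep(\Gch\times\Gch)$ under $F_1\otimes F_2$ is the universal commutative algebra over which $F_1$ and $F_2$ become isomorphic. Apply this in $\bR(U)\otimes\bL$ to $\tau$ and to
$$\Rep(\Gch)\xrightarrow{\;\E\;}\bH\otimes\bL\to\bR(U)\otimes\bL,$$
and call the resulting algebra $\B$.

The functor $\pi^*:\bR\otimes\bL\to\bR(U)\otimes\bL$ has a left adjoint, so it preserves limits. Therefore it also has a left adjoint $\pi_\sharp$ on commutative algebras. Define
$$\A:=\pi_\sharp(\B)\in\bR\otimes\bL,\qquad\sR:=(\id\otimes\Gamma_!)(\A).$$

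\step{2}
The unit $\B\to\pi^*\A$ gives isomorphisms
\begin{equation}\label{eq:eigen}
\tau(V)\otimes\pi^*\A\simeq\E(V)\otimes\pi^*\A.
\end{equation}
The right side lies in the image of $\bR\otimes\bH\otimes\bL$. Applying $\id\otimes\Gamma_!$ proves the last assertion of the proposition.

\step{3}
On free algebras we have $\pi_\sharp\Sym(M)\simeq\Sym(\pi_\natural M)$, and free algebras generate under colimits. So $\pi_\sharp$ commutes with all continuous symmetric monoidal functors that are compatible with $(\pi_\natural,\pi^*)$. In particular,
$$\A':=(\Loc\otimes\id)(\A)\simeq\pi_\sharp(\B'),$$
where $\B'\in\bL\otimes\bL\otimes\Shv(U)$ is the algebra of isomorphisms between the two copies of $\E$.

Let $\bL\otimes\bL\to\mathbf A$ be a continuous symmetric monoidal functor. Algebra maps from the image of $\A'$ to $\one_{\mathbf A}$ are then the same as isomorphisms between the two induced functors
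$$\Rep(\Gch)\to\mathbf A\otimes\bH\subseteq\mathbf A\otimes\Shv(U).$$
By (L1), these are the isomorphisms between the two functors $\bL\to\mathbf A$. Equivalently, they are the factorizations of $\bL\otimes\bL\to\mathbf A$ through $m$.

It follows that the category of $\A'$-modules is $\bL$, and that $m$ is the free module functor. Hence $\A'\simeq m^R(\one)$. Now \eqref{eq:Gamma} gives $\Loc(\sR)\simeq\one$.
\end{proof}

\sssec{}
We can now prove Theorem \ref{C}. Set $\sQ:=\sR\star-$. The commutation properties hold for the action of any object of $\bR$. For (1), note that
$$\sH_V(\sQ\F)\simeq(\tau(V)\otimes\pi^*\sR)\star\pi^*\F,$$
which lies in $\Shv(\Bun_K\times Z)\otimes\bH$ by Proposition \ref{prop:R}. For (2), apply Lemma \ref{lem:family} to the family of Lemma \ref{lem:heckefamily}. The resulting isomorphism is functorial in $\F$ and commutes with Hecke functors. For (3), apply Lemma \ref{lem:family} to the family of Section \ref{sss:Xue}. We get an isomorphism of families
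\begin{equation}\label{eq:sht}
\pr_!\,(\Frob,\id)^*\,\sH_V(\sq)=\Sht^{\sR}_I(V)\simeq\Sht_I(V),
\end{equation}
of which (3) is the case $I=\emptyset$. \qed

\section{The singular support of Hecke-lisse sheaves}\label{sec:SS}

From now on, $p$ does not divide the order of the Weyl group. In this section $K$ is still arbitrary.

\ssec{Preliminaries}

\sssec{}\label{sss:Lie}
The hypothesis on $p$ has the following standard consequences, see \cite{Jan}. There is an invariant nondegenerate form $\langle\,,\rangle$ on $\g$, which we use to identify $\g^*$ with $\g$. The centralizer of a semisimple element of $\g$ is the Lie algebra $\m$ of a Levi subgroup $M$. The decomposition $\m=\mathfrak z(\m)\oplus[\m,\m]$ is orthogonal, and $\mathfrak z(\m)$ is spanned by the differentials of the central cocharacters of $M$.

\sssec{}\label{sss:SS}
Let $\G$ be a constructible perverse sheaf on a smooth scheme $Y$ of pure dimension $n$. We use the following facts about its singular support. They are due to Beilinson \cite{Bei} and Saito \cite{Sai}; see \cite{UYZ,Bar} for $\ell$-adic coefficients.
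\begin{itemize}
\item[(S1)] $\SSupp(\G)\subseteq T^*Y$ is closed, conical and of pure dimension $n$. It commutes with smooth pullback and with pushforward along closed embeddings of smooth schemes.
\item[(S2)] Let $\varphi$ be a function with $\varphi(y)=0$. If $y$ is an isolated point of $\{y':d\varphi_{y'}\in\SSupp(\G)\}$, then the stalk of vanishing cycles $\Phi_\varphi(\G)_y$ is nonzero. This is the Milnor formula, combined with the effectivity of the characteristic cycle.
\item[(S3)] Let $i$ be the embedding of a smooth closed subscheme of codimension $d$, whose conormal bundle meets $\SSupp(\G)$ only in the zero section. Then $i^!\G[d]$ is perverse.
\end{itemize}
We also use that $\Phi_\varphi$ commutes with proper pushforward and is perverse t-exact up to a shift \cite{Ill}. These two properties pass to ind-constructible complexes. So does the fact that stalks at closed points detect vanishing, since each cohomology sheaf is the union of its constructible subsheaves.

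\sssec{}
A \emph{constituent} of an object of $\Shv(Y)$ is a constructible subobject of one of its perverse cohomology sheaves.

Each quasi-compact open substack of $\Bun_K$ is a quotient $W/Q$. Here $W$ is a smooth scheme, open in $\Bun_{G,N'}$ for a thickening $N'$ of $N$, and $Q$ is the preimage of $K$ in $G_{N'}$. We call $W$ a \emph{standard chart}.

A covector on $\Bun_K$ is a Higgs field on $X$ with poles along $N$. Let $\Nilp\subseteq T^*\Bun_K$ be the closed locus where this field is nilpotent over $U$, and let $\Nilp_W\subseteq T^*W$ be its pullback.

\ssec{The bound}

The next theorem is the ramified form of \cite[Theorem 14.4.3]{AGKRRV1}. We use the same Hecke modification as in that proof.

\begin{thm}\label{thm:SS}
Let $Z$ be a smooth connected scheme, $\F\in\HL(\Bun_K\times Z)$, and $W$ a standard chart. Then each constituent $\G$ of $\F|_{W\times Z}$ satisfies $\SSupp(\G)\subseteq\Nilp_W\times T^*Z$.
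\end{thm}

\begin{proof}
As $Q$ is connected, $\G$ is $Q$-equivariant. So the covectors in $\SSupp(\G)$ come from $\Bun_K\times Z$, and we only have to prove nilpotence.

Pullback to a deeper principal level preserves Hecke-lisse objects. We may therefore assume that $K$ is trivial, and that $Y:=\Bun_K\times Z$ is a scheme near each of the two points used below. Let $n$ be its dimension. Suppose that $\SSupp(\G)$ contains a covector $\eta=(A,\zeta)$ at $(y,z)$, with $A$ not nilpotent.

\step{1: a Hecke modification}
Choose $x\in U$ at which $A$ is not nilpotent, and a coordinate $t$ at $x$. Trivialize the bundle $y$ on the formal disc and write $A=a(t)\,dt$. Let $M$ be the Levi subgroup centralizing the semisimple part of $a(0)$. Since $\ad a(0)$ is invertible on $\g/\m$, we can change the trivialization, order by order, so that $a(t)\in\m[[t]]$.

The semisimple part of $a(0)$ is a nonzero element of $\mathfrak z(\m)$, and its nilpotent part lies in $[\m,\m]$. By Section \ref{sss:Lie}, there is a central cocharacter $\lambda$ of $M$ with
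$$\langle d\lambda,a(0)\rangle\neq0.$$
This condition depends only on $\lambda$ modulo $p$, so we may also assume that the centralizer of $\lambda$ is exactly $M$.

Let $\overline\Hk$ be the product of $Z$ with the stack of modifications of type $\le\lambda$ at a variable point of $U$. It has projections $s:\overline\Hk\to Y$ and $f:\overline\Hk\to Y\times U$, and $f$ is proper. For a suitable irreducible $V$,
$$\sH_V(\F)\simeq f_*(s^*\F\otimes\on{IC}).$$
On the open stratum $\Hk$ of modifications of type exactly $\lambda$, the complex $\on{IC}$ is constant and $s$ is smooth. Let $h\in\Hk$ be the modification of $(y,z)$ by $t^\lambda$ at $x$, and put $v:=f(h)$.

\step{2: the microlocal correspondence}
Let $\Gamma$ be the scheme of triples $(h_1,\eta_1,\xi_1)$, where $h_1\in\Hk$, $\eta_1\in T^*_{s(h_1)}Y$, $\xi_1\in T^*_{f(h_1)}(Y\times U)$, and $ds^*\eta_1=df^*\xi_1$.

Fix the point of modification. The cotangent space of the Hecke stack then consists of the Higgs fields with values in the sum of the two adjoint bundles, and $ds^*$ and $df^*$ are the two inclusions. So the equation says that the two Higgs fields agree away from that point, that the $Z$-components agree, and that the $U$-component of $\xi_1$ takes a value determined by the other data.

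Since $t^\lambda$ commutes with $a(t)$, there is a point $\gamma=(h,\eta,\xi)\in\Gamma$. Write $c\,dt$ for the $U$-component of $\xi$. To compute $c$, use the tangent vector to the path of modifications $(t-\epsilon)^\lambda$. This vector is killed by $ds$. Its image under $df$ has $U$-component $\partial_t$, and its component along $\Bun_K$ is the class of $\pm d\lambda/t$. Taking the residue against $A$, we find
$$c=\pm\langle d\lambda,a(0)\rangle\ne0.$$

We claim that both projections
$$\Gamma\to T^*Y\times U,\qquad\Gamma\to T^*(Y\times U)$$
are quasi-finite at $\gamma$. The fiber of the first is the locus in the Schubert cell $\Gr^\lambda$ on which $A$ stays regular. This is the zero locus of the vector field defined by $a(t)$. Its linearization at $t^\lambda$ is the action of $\ad a(t)$ on the tangent space, which is a quotient of $(\g/\m)[[t]]$. This action is invertible, so the zero is isolated. For the second projection, exchange the roles of the two bundles.

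Let $\Gamma^\circ$ be an open neighborhood of $\gamma$ on which both projections are quasi-finite.

\step{3: a test function}
Let $\Lambda\subseteq T^*(Y\times U)$ be the closure of the image of $\{\eta_1\in\SSupp(\G)\}\subseteq\Gamma^\circ$. By (S1) and Step 2, $\dim\Lambda\le n+1$.

There is a function $g$, on an affine neighborhood of $v$, such that $g(v)=0$, $dg_v=\xi$, and the graph of $dg$ meets $\Lambda$ in a finite set. To see this, take a finite dimensional space $E$ of functions that vanish to second order at $v$ and whose differentials span the cotangent space at every other point. Fix $g_0$ with the required $1$-jet at $v$. The pairs $(g_1,v_1)$ with $g_1\in E$, $v_1\ne v$ and $d(g_0+g_1)_{v_1}\in\Lambda$ form a variety of dimension at most $\dim E$. So $g=g_0+g_1$ works for general $g_1$.

Put $\varphi:=g\circ f$. Then $d\varphi_h=ds^*\eta$ lies in $\SSupp(s^*\G)$. Any nearby point with the same property gives a point of $\Gamma^\circ$ lying over the finite set above, and there are finitely many of those. By (S2),
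\begin{equation}\label{eq:nonzero}
\Phi_\varphi(s^*\G)_h\neq0.
\end{equation}

\step{4: vanishing}
Let $C\subseteq\Hk$ be the closed locus where $(s,\varphi)$ is not smooth, that is, where $d\varphi$ lies in the image of $ds^*$. Away from $C$, the complex $\Phi_\varphi(s^*\F)$ vanishes. By Step 2, there is an open neighborhood $O$ of $h$ in $\Hk$ such that $f|_{C\cap O}$ is quasi-finite and $\partial_tg$ does not vanish on $f(O)$.

Let $h_1\in C\cap O$ be a closed point with $\varphi(h_1)=0$, and let $v_1=f(h_1)$. The map $(\pr,g):Y\times U\to Y\times\mathbb A^1$ is \'etale at $v_1$. Hence $\Phi_g(-)_{v_1}$ kills every external product of a sheaf on $Y$ with a lisse sheaf on $U$. As $\F$ is Hecke-lisse, it kills $\sH_V(\F)$. By properness of $f$,
$$R\Gamma\big(f^{-1}(v_1),\Phi_\varphi(s^*\F\otimes\on{IC})\big)=0.$$
The complex of coefficients vanishes on a punctured neighborhood of $h_1$ in $f^{-1}(v_1)$. So its stalk at $h_1$ is a direct summand of this cohomology, and is zero.

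We have shown that $\Phi_\varphi(s^*\F)$ vanishes on $O$. Since $\Phi_\varphi\circ s^*$ is t-exact up to a shift, $\Phi_\varphi(s^*\G)$ vanishes near $h$ as well. This contradicts \eqref{eq:nonzero}.
\end{proof}

\section{Proof of Theorem \ref{D}}\label{sec:D}

\ssec{The dimension of the nilpotent cone}

This is the only place where sphericity is used. The method is that of \cite[\S2.10]{BD} and \cite[Appendix D]{AGKRRV1}.

\sssec{}
By a \emph{lattice} in a vector bundle $\E_0$ on $X$ we mean a subsheaf of $k$-vector spaces $\V$ of its sheaf of rational sections, with $\E_0(-D)\subseteq\V\subseteq\E_0(D)$ for some divisor $D$. The dual lattice $\V^D$ consists of the rational sections of $\E_0^*\otimes\Omega_X$ that pair with local sections of $\V$ without residues. Serre duality and induction on the length of $\V/\E_0(-D)$ give
$$\chi(\V^D)=-\chi(\V).$$

At a point of $\Bun_K$, let $\g_K$ be the lattice of those sections of the adjoint bundle whose restriction to $N$ lies in $\on{Lie}(K)$. It is closed under the bracket. The cotangent space at this point is $H^0(\g_K^D)$, and $\dim\Bun_K=-\chi(\g_K)$.

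\sssec{}
We recall some facts from \cite[\S\S5, 8]{Jan}. There are finitely many nilpotent orbits in $\g$. A nilpotent element $e$ determines a filtration $\g_{\ge i}$ of $\g$, with $e\in\g_{\ge2}$, and a parabolic $P$ with Lie algebra $\g_{\ge0}$. The orbit of $e$ is $G\times^P(P\cdot e)$. The map $\ad e:\g_{\ge0}\to\g_{\ge2}$ is onto, and the form $\langle e,[-,-]\rangle$ is nondegenerate on $\g_{\ge-1}/\g_{\ge0}$.

\begin{prop}\label{prop:dim}
If $K$ is spherical, then $\dim\Nilp\le\dim\Bun_K$.
\end{prop}

\begin{proof}
Take a point of $\Nilp$ over any algebraically closed field, with Higgs field $A$ generically conjugate to $e$. Then $A$ determines a reduction to $P$ at the generic point of $X$, and hence over all of $X$. Along $N$, the position of this reduction relative to the level structure is one of finitely many double cosets $P_NbK$. Replace $K$ by $bKb^{-1}$.

Our point thus lifts to the stack $\mathcal N$ that classifies the following data:
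\begin{itemize}
\item a $P$-bundle with a level structure for the smooth group $P_N\cap K$;
\item a section $A$ of the lattice $\mathfrak n:=\g_K^D\cap(\g_{\ge2}\otimes\Omega_X)$, generically in $P\cdot e$. Here and below, intersections are taken inside rational sections.
\end{itemize}
The finitely many stacks $\mathcal N$ are representable over $\Nilp$, and together they cover its geometric points. So it is enough to bound $\dim\mathcal N$.

Put $\g_K^{i}:=\g_K\cap\g_{\ge i}$. As $P_N\cap K$ is smooth, the deformation theory of $\mathcal N$ is governed by the complex
$$\ad A:\g_K^0\longrightarrow\mathfrak n.$$
This map is generically onto, so the second hypercohomology vanishes. Therefore
$$\dim\mathcal N\le\dim\mathbb H^1-\dim\mathbb H^0=\chi(\mathfrak n)-\chi(\g_K^0).$$
The orthogonal of $\g_{\ge2}$ is $\g_{\ge-1}$, so that $\mathfrak n=(\g_K/\g_K^{-1})^D$. Setting $\V:=\g_K^{-1}/\g_K^0$, we obtain
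$$\dim\mathcal N\le-\chi(\g_K)+\chi(\g_K^{-1})-\chi(\g_K^0)=\dim\Bun_K+\chi(\V).$$

Finally, the pairing $\langle A,[-,-]\rangle$ on $\V$ is generically nondegenerate. It has no residues, because $\g_K$ is closed under the bracket and $A$ is a section of $\g_K^D$. It therefore embeds $\V$ into $\V^D$. Hence $\chi(\V)\le-\chi(\V)$, that is, $\chi(\V)\le0$.
\end{proof}

\ssec{Detection by fibers}

Assume from now on that $K$ is spherical. For $y\in\Bun_K(k)$, write $y^!:\Shv(\Bun_K\times Z)\to\Shv(Z)$ for the $!$-fiber. These functors are not jointly conservative on ind-constructible sheaves, since they miss objects supported at generic points.

\begin{prop}\label{prop:conservative}
Let $Z$ be a smooth stack and $\F\in\HL(\Bun_K\times Z)$. If $y^!\F=0$ for all $y\in\Bun_K(k)$, then $\F=0$.
\end{prop}

\begin{proof}
We may assume that $Z$ is a smooth connected scheme. Suppose that $\F$ is nonzero on $W\times Z$, for a standard chart $W$. Let $W'\subseteq W$ be the smallest closed subset such that $\F|_{W\times Z}$ is supported on $W'\times Z$.

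Replace $W$ by an open subset meeting $W'$, so that $W'$ is smooth and connected, of dimension $d$ say. By Proposition \ref{prop:dim}, we can also arrange that the fibers of $\Nilp_W$ over $W'$ have dimension at most $\dim W-d$. By minimality of $W'$, the restriction of $\F$ is the pushforward of a nonzero object $\F'\in\Shv(W'\times Z)$.

Let $\G$ be a constituent of $\F'$, and let $(\xi,\zeta)\in\SSupp(\G)$ be a covector over $w\in W'$. By (S1) and Theorem \ref{thm:SS}, the fiber of $\Nilp_W$ at $w$ contains the whole preimage of $k\cdot\xi$ under $T_w^*W\to T_w^*W'$. If $\xi\neq0$, this preimage has dimension $\dim W-d+1$, which is too large. So $\xi=0$.

Now (S3) applies to $i_w:\{w\}\times Z\to W'\times Z$, for every $w\in W'(k)$: the functor $i_w^![d]$ sends each constituent of $\F'$ to a perverse sheaf. This functor is continuous and has finite cohomological amplitude. It follows that
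$$i_w^!\G[d]\;\hookrightarrow\;i_w^!\big({}^p\!H^j(\F')\big)[d]\simeq{}^p\!H^j\big(i_w^!\F'[d]\big)$$
for each constituent $\G\subseteq{}^p\!H^j(\F')$. The right side vanishes by hypothesis. But a nonzero $\G$ is constructible, so $i_w^!\G\ne0$ for some $w\in W'(k)$. This is a contradiction.
\end{proof}

\ssec{Conclusion}

The category $\Shv(Z)$ is dualizable, so the functor of Theorem \ref{D} is fully faithful. Let $\F\in\HL(\Bun_K\times Z)$, and let $\Pi$ be the colocalization attached to $B=Z$ and $\mathbf B=\Shv(Z)$.

By Lemma \ref{lem:Pi}, we have $\sH_V(\Pi\F)\simeq\Pi(\sH_V\F)$. By the same lemma, $\Pi$ preserves $\Shv(\Bun_K\times Z)\otimes\bH$. So $\Pi\F$ is Hecke-lisse, and hence so is the cone $\F'$ of $\Pi\F\to\F$.

This cone is right orthogonal to all the objects $y_!\e\boxtimes\G$, which means that $y^!\F'=0$ for all $y\in\Bun_K(k)$. By Proposition \ref{prop:conservative}, $\F'=0$. Thus $\F\in\Shv(\Bun_K)\otimes\Shv(Z)$, and Theorem \ref{C} gives
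$$\F\simeq\sQ\F\simeq(\sQ\otimes\id)(\F)\in\HL(\Bun_K)\otimes\Shv(Z).$$
This proves Theorem \ref{D}. \qed

\section{Proofs of Theorems \ref{A} and \ref{B}}\label{sec:AB}

Write $\C:=\HL(\Bun_K)$. By Theorem \ref{C}, it is a retract of $\Shv(\Bun_K)$, hence dualizable. Also, $\sH_V\simeq\sH_V\sQ\simeq\sQ\sH_V$ on $\C$. Together with Lemma \ref{lem:heckefamily}, this shows that $\sH_V$ maps $\C$ to $\C\otimes\bH^{\otimes I}$.

\ssec{Proof of Theorem \ref{A}}

\sssec{}
We first show that $\sq\in\C\otimes\C$. It is Hecke-lisse in the first variable, so Theorem \ref{D}, with $Z=\Bun_K$, gives $\sq\in\C\otimes\Shv(\Bun_K)$.

Inverting a modification identifies the transpose of a Hecke kernel with another Hecke kernel. With superscripts indicating the variable, and $V'$ the twist of $V$ by the Chevalley involution, this reads
\begin{equation}\label{eq:transpose}
\sH_V^{(2)}(\Delta_!\e)\simeq\sH^{(1)}_{V'}(\Delta_!\e).
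\end{equation}
Applying $\sQ$ in the first variable, we get $\sH_V^{(2)}(\sq)\simeq\sH^{(1)}_{V'}(\sq)$. So $\sq$ is also Hecke-lisse in the second variable. Therefore $\sq\simeq(\id\otimes\sQ)(\sq)\in\C\otimes\C$.

\sssec{}
Let $\alpha:\C\to\C^\vee$ be the functor defined by $\ev$, and $\beta:\C^\vee\to\C$ the one defined by $\sq$. Since $\sQ$ commutes with the operations in the second variable,
$$\beta\alpha(\F)=\pr_{1!}(\sq\otimes\pr_2^*\F)\simeq\sQ\big(\pr_{1!}(\Delta_!\e\otimes\pr_2^*\F)\big)\simeq\sQ(\F)\simeq\F.$$
Dualizing, $\alpha^\vee\beta^\vee\simeq\id$. But $\alpha^\vee\simeq\alpha$, because $\ev$ is symmetric. So $\alpha$ has both a left and a right inverse. It is therefore an equivalence, with inverse $\beta$. \qed

\ssec{Proof of Theorem \ref{B}}

\sssec{}
The functor $\Frob^*$ preserves $\C$, since the Hecke kernels are defined over $\Fq$ and Frobenius pullback preserves $\bH$. On $\C\otimes\C\subseteq\Shv(\Bun_K\times\Bun_K)$, the counit $\ev$ is the functor $C_c(\Delta^*(-))$. So Theorem \ref{A} computes the trace as
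$$\Tr(\Frob^*\circ\sH_V,\C)\simeq\pr_!\,\Delta^*(\Frob\times\id)^*\,\sH_V(\sq)=\Sht_I^\sR(V).$$
By \eqref{eq:sht}, this is $\Sht_I(V)$. Both identifications are isomorphisms of families, so they are natural in $V$ and compatible with fusion. The case $I=\emptyset$ is the first assertion of the theorem.

\sssec{}
It remains to treat the partial Frobenius at a leg $i\in I$. On the trace, it is by definition the cyclic rotation of the factor $\sH_{V_i}$. One commutes this factor past $\Frob^*$, which pulls back the $i$-th leg by Frobenius, and then moves it across the counit and across the unit.

Moving it across $\ev$ is the transposition of the Hecke kernel. Moving it across $\sq$ is $\sQ$ applied to \eqref{eq:transpose}, because the isomorphism $\sQ|_\C\simeq\id$ commutes with Hecke functors. With $\Delta_!\e$ in place of $\sq$, these same moves take the first modification of an iterated shtuka to the last place. That is the definition of the partial Frobenius of $\Sht$, see \cite{Laf}.

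So the rotation of the trace is the map that the partial Frobenius induces on $\Sht^\sR$. Now the partial Frobenius at $i$ is an isomorphism of lisse families in the remaining legs, on the stack $A=U$ given by the $i$-th leg. By the functoriality in Lemma \ref{lem:family}, it commutes with \eqref{eq:sht}. \qed

\ssec{Proof of Theorem B$'$}

The level $K$ is spherical by Example \ref{ex:tame}. Consider the stack of triples consisting of a bundle and two $K$-reductions $\kappa_1,\kappa_2$ along $N$, with $(\kappa_2,\kappa_1)$ in relative position $KwK$. The functor $T_w$ is $*$-pullback along the projection given by $\kappa_2$, followed by $!$-pushforward along the one given by $\kappa_1$. It commutes with Hecke functors, so it preserves $\C$ and commutes with $\sQ$.

As in the previous proof, the trace of $\Frob^*\circ T_w$ equals $\cS^\sR_\emptyset$, where
$$\cS_I(V):=\pr_!\,(\Frob,\id)^*\,\sH_V\,T_w(\Delta_!\e).$$
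This is the cohomology of the stack of shtukas with a $K$-reduction $\kappa$ along $N$ such that $(\kappa,\Frob\kappa)$ is in position $KwK$. By Lang's theorem, this stack is the quotient by $G_N(\Fq)$ of the product of $Y_w$ with the stack of shtukas of principal level $N$. Hence
$$\cS_I(V)\simeq\big(\Sht_{N,I}(V)\otimes C_c(Y_w)\big)_{G_N(\Fq)},$$
where $\Sht_N$ is the family at principal level. So $\cS$ is lisse by Section \ref{sss:Xue}, and Lemma \ref{lem:family} gives $\cS^\sR_\emptyset\simeq\cS_\emptyset$. This is the desired formula. \qed

\end{document}
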